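\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sC}{\mathsf C}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\eps}{\varepsilon}
\newcommand{\eqd}{\stackrel{d}{=}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\title{A single ring theorem for matrices with randomly permuted rows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
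We study the spectrum of $A_n=D_n\Pi_nB_n$, where $\Pi_n$ is a uniform permutation matrix, $D_n$ is a diagonal matrix of i.i.d.\ phases with a bounded density, and $B_n$ is deterministic. The matrix $B_n$ may be sparse, dense or heavy-tailed. Apart from a logarithmic moment condition, we assume only that it is asymptotically nonsingular and not close to a weighted permutation matrix.

We prove that the eigenvalue distribution of $A_n$ is asymptotically deterministic and rotationally invariant, and that the support of every limit is exactly one annulus. The outer radius is the infimum over $0<q\le2$ of a normalized entrywise $\ell^q$ norm of $B_n$. The inner radius is the reciprocal of the same quantity for $B_n^{-1}$. The single ring phenomenon thus extends from unitary invariance to permutation invariance, although the singular values no longer determine the radii.

Without the phases, the same description holds for the measure produced by Hermitization. As applications, the limiting spectrum of self-normalized heavy-tailed matrices fills the unit disk, and that of heavy-tailed Markov matrices fills a smaller disk of explicit radius.
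\end{abstract}

\section{Introduction}

The single ring theorem describes the eigenvalues of $U_nB_n$, where $U_n$ is Haar unitary. Whatever the limiting singular value law $\nu$ of $B_n$, and however many gaps it has, the eigenvalues fill one annulus, with radii
\begin{equation}\label{eq:haar}
 r_+=\Big(\int s^2\,d\nu\Big)^{1/2},\qquad r_-=\Big(\int s^{-2}\,d\nu\Big)^{-1/2}.
\end{equation}
This was predicted by Feinberg and Zee \cite{FZ} and established for the limiting operator by Haagerup and Larsen \cite{HaL}. Convergence of the eigenvalue distribution was proved, under technical assumptions, by Guionnet, Krishnapur and Zeitouni \cite{GKZ}; see also \cite{RV}.

Sparse and heavy-tailed matrices are far from unitarily invariant, and their limiting spectra have been studied model by model. Limits exist for i.i.d.\ heavy-tailed matrices \cite{BCC}, heavy-tailed Markov matrices \cite{BCCP}, sparse Bernoulli matrices \cite{SSS} and random regular digraphs \cite{HH}. Such limits are usually known only through a distributional recursion on a tree, from which even the support is hard to read off. The physics literature locates the boundary by a linear stability analysis \cite{MNR}. For the Markov model, \cite{BCCP} conjectures that the support is a disk of radius less than one.

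Our starting point is the work of Heiny and Louvaris \cite{HL} on heavy-tailed matrices with rows normalized in $\ell^2$. They construct the limiting law and prove that its outer support radius is one. They also show that, for a measure described by what they call a fresh cavity recursion, the outer radius is an infimum of fractional moments of the recursion weights. That criterion says nothing about the spectrum inside the outer circle.

All these ensembles are invariant, exactly or up to loops, under permutations of the rows. The purpose of this paper is to show that, for asymptotically nonsingular matrices, this symmetry forces a single ring, and to compute both radii. We permute the rows of an arbitrary matrix $B_n$, with no independence, sparsity or tree structure assumed. The radii are given by entrywise $\ell^q$ norms of $B_n$ and $B_n^{-1}$, optimized over $q\in(0,2]$. The exponent $q=2$ corresponds to \eqref{eq:haar}. A smaller exponent may be optimal, as in the frozen phase of directed polymers on trees \cite{DS}. The random permutation is essential: rotationally invariant limits with several components occur for independent entries with a variance profile \cite{HS}.

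Permutation invariant matrices are asymptotically free only over the diagonal \cite{ACDGM}, so the scalar formulas of \cite{HaL} are not available. We derive instead a cavity equation in which $B_n$ is surrounded by i.i.d.\ diagonal fields, by an edge-by-edge interpolation in the spirit of \cite{BGT}. The absence of gaps rests on two facts about this equation. A dimension count shows that each family of fields stays on one scale as the regularization vanishes. The radial density dominates a Dirichlet form, through an identity related to the concavity of the Bethe permanent \cite{Von}, and this form can degenerate only for weighted permutation matrices. For the radii, we reduce to the smoothing transform \cite{DL} and follow the fractional moment strategy of \cite[Section~4.2]{HL}. To pass to eigenvalues we use the capacity method of \cite{Gur,AO} and a fractional moment bound as in \cite{AM}. Capacity bounds are applied to variance profiles in \cite{HS}.

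Three limitations should be noted. We prove convergence of eigenvalues only in the presence of continuous phases; for $\Pi_nB_n$ we identify the measure to which they converge whenever Hermitization is valid. We exclude a macroscopic kernel, and hence the model of \cite{SSS}. Finally, we bound the limiting density from below but do not prove absolute continuity.

\subsection{Notation}

For an $n\times n$ matrix $M$, let $s_1(M)\ge\dots\ge s_n(M)$ be its singular values, and let $\nu_M$ and $\mu_M$ be its empirical singular value and eigenvalue measures. We write $M_i$ for its $i$th row, and $\|M\|$, $\|M\|_F$ for its operator and Frobenius norms. The coordinate projection on $I\subset[n]$ is $P_I$. The symbols $\bi,\bj$ denote a uniform row index and a uniform column index, independent of everything else. For random quantities, $o(\cdot)$ is meant in probability. A matrix is \emph{monomial} if each row and column has at most one nonzero entry.

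Put $\|M\|_0=\frac1n\sum_k\min\{s_k(M),1\}$. This is subadditive, and for $K\ge1$,
\begin{equation}\label{eq:ideal}
 \|MN\|_0,\ \|NM\|_0\le K\|N\|_0+\nu_M((K,\infty)).
\end{equation}
For sequences of possibly random matrices, $M\approx N$ means $\E\|M_n-N_n\|_0\to0$, and $M$ is \emph{tight} if the measures $\E\nu_{M_n}$ are tight. We use the following elementary facts freely.
\begin{itemize}[leftmargin=*,itemsep=0pt]
\item The relation $\approx$ is preserved under multiplication by a tight sequence.
\item $M\approx0$ if and only if $\|MQ\|=o(1)$ for some projections $Q$ of corank $o(n)$. If $\|M\|$ is bounded, this is equivalent to $\|M\|_F^2=o(n)$.
\item If $M\approx N$ and $M^{-1}$ is tight, then $N$ has rank $n-o(n)$, and $N^{-1}\approx M^{-1}$ when $N$ is invertible.
\end{itemize}

\section{The model and main results}

Let $B_n$ be deterministic complex $n\times n$ matrices satisfying the following conditions.
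\begin{enumerate}[label=\textup{(A\arabic*)},leftmargin=*]
\item $\nu_{B_n}\Rightarrow\nu$ with $\nu(\{0\})=0$, and $\log(1+s)$ is uniformly integrable for $(\nu_{B_n})$.
\item $\liminf_{n\to\infty}\inf\{\|B_n-N\|_0:N\text{ monomial}\}>0$.
\end{enumerate}
Let $\Pi_n$ be a uniform permutation matrix and $D_n=\diag(d_1,\dots,d_n)$ a unitary diagonal matrix independent of $\Pi_n$. Set
\[
 A_n:=D_n\Pi_nB_n .
\]

\subsection{The limiting eigenvalue measure}

\begin{theorem}[Existence of the limit]\label{thm:limit}
Assume \textup{(A1)} and \textup{(A2)}. Every subsequence has a further subsequence along which the following holds, for a deterministic rotationally invariant probability measure $\mu$ on $\mathbb C$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For every choice of $D_n$, including $D_n=I$, and every $z\ne0$,
\begin{equation}\label{eq:brown}
 \lim_{t\downarrow0}\lim_{n\to\infty}\frac1{2n}\log\det\big(t^2+(A_n-z)(A_n-z)^*\big)=\int\log|z-w|\,\mu(dw),
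\end{equation}
where the inner limit is in probability.
\item If the $d_i$ are i.i.d.\ with a fixed bounded density on the unit circle, then $\mu_{A_n}\Rightarrow\mu$ in probability.
\end{enumerate}
\end{theorem}

Condition (A2) cannot be dropped. If $B_n$ is diagonal, with $\lfloor\sqrt n\rfloor$ diagonal entries equal to $0$ and the others equal to $1$, then \eqref{eq:brown} gives the uniform law on the unit circle. But all cycles of $\Pi_n$, apart from some of total length $o(n)$, meet a zero, so $\mu_{A_n}\Rightarrow\delta_0$. For monomial matrices with i.i.d.\ weights, see \cite{NN}.

\subsection{The single ring theorem}

The radii must be insensitive to perturbations that are small in $\|\cdot\|_0$. For a deterministic sequence $M=(M_n)$ and $0<q\le2$, we therefore define
\[
 \cN_q(M):=\inf_{M'\approx M}\ \liminf_{n\to\infty}\Big(\frac1n\sum_{i,j}|M'_{ij}|^q\Big)^{1/q}\in[0,\infty],
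\]
the infimum being over deterministic sequences. If $B_n$ is singular, $B_n^{-1}$ denotes its Moore--Penrose inverse. The following is our main result.

\begin{theorem}[Single ring theorem]\label{thm:ring}
Assume \textup{(A1)} and \textup{(A2)}, and restrict $n$ to a sequence along which \eqref{eq:brown} holds.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item There are $0\le r_-\le r_+\le\infty$ such that
\[
 \supp\mu=\{z\in\mathbb C:r_-\le|z|\le r_+\}.
\]
On every compact subset of $\{r_-<|z|<r_+\}$, the measure $\mu$ dominates a positive multiple of Lebesgue measure.
\item The radii are given by
\[
 r_+=\inf_{0<q\le2}\cN_q(B),\qquad \frac1{r_-}=\inf_{0<q\le2}\cN_q(B^{-1}).
\]
\item Suppose that $s^2$ is uniformly integrable for $(\nu_{B_n})$ and that $\frac1n\sum_{i,j}|B_{ij}|^2\delta_{|B_{ij}|^2}$ converges weakly to a measure $\Lambda$ on $[0,\infty)$. Then
\begin{equation}\label{eq:explicit}
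 r_+^2=\inf_{0<p\le1}\Big(\int w^{p-1}\,\Lambda(dw)\Big)^{1/p}.
\end{equation}
The same statement holds with $B^{-1}$ and $1/r_-$ in place of $B$ and $r_+$.
\end{enumerate}
\end{theorem}

If the entries of $B_n$ are uniformly small, then $\Lambda$ is concentrated at zero, only $p=1$ contributes, and \eqref{eq:explicit} is the first formula in \eqref{eq:haar}. In contrast, let $B_n$ be block diagonal with blocks $\left(\begin{smallmatrix}1&L\\0&1\end{smallmatrix}\right)$, $L\ge2$. Then
\[
 r_+=1/r_-=\inf_{0<q\le2}(1+L^q/2)^{1/q}\le L^{0.86},
\]
as one sees by taking $q=1/\log L$, whereas \eqref{eq:haar} gives an outer radius of order $L$.

\subsection{Self-normalized and Markov matrices}

For $0<\alpha<2$, let $\mu_\alpha^{\rm SN}$ be the limiting eigenvalue law of the matrices with entries $X_{ij}/(\sum_k|X_{ik}|^2)^{1/2}$, where the $X_{ij}$ are i.i.d.\ with tail index $\alpha$ \cite[Theorem~2.1]{HL}. For $0<\alpha<1$, let $\mu_\alpha^{\rm M}$ be the limiting law of the Markov matrices with entries $X_{ij}/\sum_kX_{ik}$, where $X_{ij}\ge0$ and $\Pp(X_{ij}>s)\sim cs^{-\alpha}$ \cite[Theorem~1.2]{BCCP}. In both models the entries have a bounded density.

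\begin{corollary}[Heavy-tailed models]\label{cor:heavy}
The support of $\mu_\alpha^{\rm SN}$ is the whole closed unit disk. The support of $\mu_\alpha^{\rm M}$ is the whole closed disk of radius
\[
 r_\alpha=\inf_{\alpha<q\le2}\Big(\frac{\Gamma(q-\alpha)}{\Gamma(q)\Gamma(1-\alpha)}\Big)^{1/q}\le\sqrt{1-\alpha}.
\]
\end{corollary}

The second statement confirms the conjecture of \cite{BCCP} on the support. Taking $q=3/2$ shows that $r_\alpha$ is much smaller than $\sqrt{1-\alpha}$ as $\alpha\uparrow1$.

\section{Proof of Theorem~\ref{thm:limit}}

{\it In this section and the next, \textup{(A1)} and \textup{(A2)} are in force and the index $n$ is usually suppressed. Raising the singular values of $B$ that are below $1/n$ to $1/n$ affects neither \eqref{eq:brown}, nor the quantities $\cN_q$, nor Lemma~\ref{lem:expansion}. We therefore take $B$ invertible, except in Subsection~\ref{sec:eigen}.}

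We first turn (A2) into an expansion property. We then compute the regularized potential from a cavity equation, and finally remove the regularization.

\subsection{Nondegeneracy and expansion}

Call a deterministic sequence $B$ \emph{nondegenerate} if $B$ and $B^{-1}$ are tight and (A2) holds. Then $B^*$ and $B^{-1}$ are nondegenerate too. We index $2n\times2n$ matrices by $\sR\sqcup\sC$, where $\sR$ (rows) and $\sC$ (columns) are copies of $[n]$. For an $n\times n$ matrix $N$, put
\[
 \cG(N):=\begin{pmatrix}I&N\\-N^*&I\end{pmatrix}^{-1}
 =\begin{pmatrix}(I+NN^*)^{-1}&-(I+NN^*)^{-1}N\\N^*(I+NN^*)^{-1}&(I+N^*N)^{-1}\end{pmatrix}.
\]
This is a contraction. By the resolvent identity, $N\approx N'$ implies $\cG(N)\approx\cG(N')$.

\begin{lemma}[Recognizing monomial matrices]\label{lem:mono}
Let $N$ and $N^{-1}$ be tight and $\cG=\cG(N)$. Suppose that, up to $\approx$, one of $\cG_{\sR\sR},\cG_{\sC\sC}$ is diagonal and $\cG_{\sR\sC}$ has at most one nonzero entry per row. Then $N\approx N'$ with $N'$ monomial.
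\end{lemma}

\begin{proof}
We have $N=-\cG_{\sR\sR}^{-1}\cG_{\sR\sC}=-\cG_{\sR\sC}\cG_{\sC\sC}^{-1}$. Hence $N\approx N''$, where $N''$ has at most one nonzero entry per row. Since $N''$ has rank $n-o(n)$, it becomes monomial after $o(n)$ rows are erased.
\end{proof}

For $J\subset[n]$, let $Q_J$ be the orthogonal projection on the range of $BP_J$, and set
\[
 \ell_i(J):=(Q_J)_{ii},\qquad \Upsilon(J):=\frac1n\sum_i\ell_i(J)(1-\ell_i(J)).
\]
A \emph{random set of density $q$} contains each index independently with probability $q$.

\begin{lemma}[Random column spans]\label{lem:span}
If $B$ is nondegenerate and $J$ is a random set of density $q_n\to q\in(0,1)$, then $\liminf_n\E\Upsilon(J)>0$.
\end{lemma}

\begin{proof}
Suppose that $\E\Upsilon(J)\to0$ along a subsequence. Call a density \emph{closed} if, for a random set $J$ of that density, there are sets $I=I(J)$ with
\[
 P_{I^c}BP_J\approx0,\qquad |I|\le|J|+o(n).
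\]
Changing $o(n)$ indices does not affect this property. So the closed densities form a closed subset of $[0,1]$, and the choice $I=\{i:\ell_i(J)>1/2\}$ shows that it contains $q$.

Since $B^{-1}$ is tight, $P_{I^c}BP_J\approx0$ always implies $|I|\ge|J|-o(n)$. This relation passes from two pairs $(I_1,J_1)$, $(I_2,J_2)$ to their union and to their intersection, while the total sizes are unchanged. Taking $J_1,J_2$ independent, we see that the closed densities are stable under $(q_1,q_2)\mapsto q_1q_2$ and $(q_1,q_2)\mapsto1-(1-q_1)(1-q_2)$. The numbers $1-(1-q^k)^l$ are dense in $[0,1]$, so $1/2$ is closed.

Let $J$ have density $1/2$, and put $I=I(J)$, $I'=I(J^c)$. Then $P_{(I\cup I')^c}B\approx0$, so $|I\cup I'|=n-o(n)$ and $I'$ agrees with $I^c$ up to $o(n)$ indices. Hence $P_IB\approx BP_J$, and the commutator of $P_I\oplus P_J$ with $\cG=\cG(B)$ has squared Frobenius norm $o(n)$.

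In the $\sC\sC$ block, this squared norm has mean $\frac12\sum_{j\ne j'}|\cG_{jj'}|^2$. In row $i$ of the $\sR\sC$ block it is at least
\[
 \sum_{j\in J}|\cG_{ij}|^2\cdot\sum_{j'\notin J}|\cG_{ij'}|^2,
\]
whose mean is $\frac14\sum_{j\neq j'}|\cG_{ij}|^2|\cG_{ij'}|^2\ge\frac14(\sum_j|\cG_{ij}|^2-\max_j|\cG_{ij}|^2)^2$. Lemma~\ref{lem:mono} now contradicts (A2).
\end{proof}

\begin{lemma}[Expansion]\label{lem:expansion}
For every $\eps\in(0,1/2)$ there is $c>0$ such that, with probability tending to one, $\|P_{J^c}\Pi BP_J\|_0\ge c$ for all $J$ with $\eps n\le|J|\le(1-\eps)n$.
\end{lemma}

\begin{proof}
For fixed $J$ we have $P_{J^c}\Pi=\Pi P_{I^c}$, with $I$ uniform among the sets of size $k=|J|$. Let $\eta>0$. Since $Q_J=BP_JB^{-1}Q_J$, \eqref{eq:ideal} gives $c>0$ such that, for large $n$, $\|P_{I^c}BP_J\|_0<c$ implies $\sum_{i\notin I}\ell_i(J)\le\eta n$. As $\sum_i\ell_i(J)=|I|$, it follows that $\sum_i|\ell_i(J)-\mathbf 1_I(i)|\le2\eta n$. In that case $\Upsilon(J)\le2\eta$, and $I$ differs from $\{i:\ell_i(J)>1/2\}$ in at most $4\eta n$ indices.

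Adding an index to $J$ adds a rank-one projection to $Q_J$, and so changes $\Upsilon$ by at most $1/n$. Apply Lemma~\ref{lem:span} and the bounded differences inequality at density $k/n$. We obtain $c_1=c_1(\eps)>0$ such that, for all small $\eta$, at most $(n+1)e^{-c_1n}\binom nk$ sets of size $k$ have $\Upsilon(J)\le2\eta$. Each of them violates the claim with probability at most $\binom nk^{-1}\sum_{l\le4\eta n}\binom nl$. For small $\eta$ the union bound tends to zero.
\end{proof}

\subsection{The cavity equations}

Fix $r,t>0$ and put $\tau=\log r^2$. For nonnegative \emph{fields} $w=((x_i)_{i\in\sR},(y_j)_{j\in\sC})$, let
\begin{equation}\label{eq:H}
 H(w):=\begin{pmatrix}t+\diag(x_i)&B\\-B^*&t+\diag(y_j)\end{pmatrix},\qquad G:=H(w)^{-1}.
\end{equation}
Put $\sigma_e=1$ for $e\in\sR$ and $\sigma_e=-1$ for $e\in\sC$. From $H^*=\diag(\sigma)H\diag(\sigma)$ and $H+H^*=2\diag(t+w)$ we get
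\begin{equation}\label{eq:ward}
 \|G\|\le1/t,\qquad G_{ef}G_{fe}=\sigma_e\sigma_f|G_{ef}|^2,\qquad G_{ee}=\sum_f(t+w_f)|G_{ef}|^2 .
\end{equation}
Let $g_e\in(0,1/t]$ be the value of $G_{ee}$ when $w_e$ is replaced by $0$. This replacement multiplies row $e$ of $G$ by $1+w_eg_e$. The matrix $Z:=\diag(w)^{1/2}G\diag(w)^{1/2}$ is a contraction. Define
\[
 \beta_e:=w_eG_{ee}=\frac{w_eg_e}{1+w_eg_e},\qquad V_e:=\beta_e(1-\beta_e),\qquad
 \kappa_{ef}:=|Z_{ef}|^2\mathbf 1_{e\ne f}=\kappa_{fe}.
\]
Applying \eqref{eq:ward} with $w_e=0$ gives, for positive fields,
\begin{equation}\label{eq:deriv}
 \frac{\partial\log g_e}{\partial\log w_f}=-\sigma_e\sigma_f\frac{\kappa_{ef}}{V_e},\qquad
 \sum_f\frac{\kappa_{ef}}{V_e}\le\max_f\frac{w_f}{t+w_f},\qquad
 \Big|\frac{\partial\log g_e}{\partial\log t}\Big|\le1 .
\end{equation}

The \emph{cavity equations} for two random variables $x,y\in(0,r^2/t]$ are
\begin{equation}\label{eq:cavity}
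 x\eqd r^2g_\bj(w),\qquad y\eqd r^2g_\bi(w),
\end{equation}
where the coordinates of $w$ are independent, with $x_i\eqd x$ and $y_j\eqd y$.

We solve them on the space $\Omega$ of i.i.d.\ uniform $[n]$-valued labels on the rooted $2n$-ary tree. The root label selects the row or column, and the $2n$ subtrees supply the fields. By \eqref{eq:deriv}, the resulting map on $(\log x,\log y)\in L^\infty(\Omega)^2$ is a contraction with constant $r^2/(r^2+t^2)$. By the implicit function theorem its fixed point is $C^1$ in $(\tau,\log t)$. The derivatives are bounded independently of $n$ and $B$, locally uniformly in $(r,t)$.

From now on $w$ is this solution, and $x$ and $y$ are evaluated at independent points of $\Omega$. Put $\beta=xy/(r^2+xy)$ and
\begin{gather*}
 \phi_{n,t}(r):=\frac1n\E\log\det H(w)-\E\log\Big(1+\frac{xy}{r^2}\Big),\\
 F_{n,t}:=\E\beta,\qquad \gamma_{n,t}:=\E\frac{t(x+y)}{r^2+xy}=\frac tn\E\Tr G,\qquad \chi_{n,t}:=\partial_\tau F_{n,t}.
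\end{gather*}
We also need the derivatives
\[
 a:=\partial_\tau\log x,\qquad b:=-\partial_\tau\log y,\qquad
 \eta_e:=\sigma_e\partial_\tau\log w_e,\qquad \bar\eta_e:=-\sigma_e\partial_\tau\log g_e .
\]
Since $g_e$ does not depend on $w_e$, the cavity equations give
\begin{equation}\label{eq:laws}
 (\beta_\bi,\eta_\bi,\bar\eta_\bi)\eqd(\beta,a,b+1),\qquad
 (\beta_\bj,\eta_\bj,\bar\eta_\bj)\eqd(\beta,b,a-1).
\end{equation}

\begin{lemma}[The radial density dominates a Dirichlet form]\label{lem:dirichlet}
We have $\partial_\tau\phi_{n,t}=F_{n,t}$, $t\partial_t\phi_{n,t}=\gamma_{n,t}$, and
\begin{equation}\label{eq:dirichlet}
 2\chi_{n,t}\ge\frac1n\E\sum_{e,f}\kappa_{ef}(\eta_f-\bar\eta_e)^2 .
\end{equation}
In particular, $\phi_{n,t}$ is convex in $\tau$.
\end{lemma}

\begin{proof}
As $\partial\log\det H/\partial\log w_e=\beta_e$, \eqref{eq:laws} yields
\[
 \partial_\tau\phi_{n,t}=\E\beta(a-b)-\E\beta(a-b-1)=\E\beta .
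\]
In the derivative with respect to $t$, the variations of the fields cancel in the same way, leaving $\frac1n\E\Tr G$.

Next, $\chi_{n,t}=\E[\beta(1-\beta)(a-b-1)]$. By \eqref{eq:laws},
\[
 \frac1n\E\sum_eV_e(\eta_e^2-\bar\eta_e^2)=\E\big[\beta(1-\beta)\big(a^2-(b+1)^2+b^2-(a-1)^2\big)\big]=2\chi_{n,t}.
\]
By \eqref{eq:deriv}, $\sum_f\kappa_{ef}\eta_f=V_e\bar\eta_e$ and $\sum_f\kappa_{ef}\le V_e$. Expanding the square and using the symmetry of $\kappa$, we find that $\sum_{e,f}\kappa_{ef}(\eta_f-\bar\eta_e)^2\le\sum_eV_e(\eta_e^2-\bar\eta_e^2)$.
\end{proof}

\subsection{The regularized potential}

\begin{proposition}[Cavity formula]\label{prop:bethe}
Fix $r,t>0$. Uniformly over all matrices $B$, all diagonal unitaries $D$ and all $z$ with $|z|=r$,
\[
 \E\Big|\frac1n\log\det\big(t^2+(A-z)(A-z)^*\big)-\phi_{n,t}(r)\Big|\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
The matrix $A-z$ has the singular values of $M=B-z(D\Pi)^*$. Reveal the nonzero positions of $\Pi^*$ in uniformly random order. Start from $H_0=H(w)$, with $w$ independent of $\Pi$. If the next position is $(i,j)$, obtain $H_{k+1}$ from $H_k$ by adding, in the block indexed by $i\in\sR$ and $j\in\sC$, the matrix
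\[
 N=\begin{pmatrix}-x_i&-\zeta\\\bar\zeta&-y_j\end{pmatrix},\qquad \zeta=z\bar d_j .
\]
Each $H_k$ has the form \eqref{eq:H}, and $\det H_n=\det(t^2+MM^*)$. Below, $G$ and $g_e$ refer to $H_k$, and constants depend only on $r$ and $t$. Given the past, $i$ and $j$ are independent and uniform among the $m=n-k$ unused rows and columns. Hence the $(i,j)$ and $(j,i)$ entries of a bounded matrix determined by the past have mean modulus $O(m^{-1/2})$.

\emph{One step.} Let $G_\circ$ be the block of $G$ on $\{i,j\}$. The step multiplies the determinant by $\det(I+G_\circ N)$. It subtracts $G_{\cdot\circ}TG_{\circ\cdot}$ from $G$, where $T=N(I+G_\circ N)^{-1}$. Since $(I+G_\circ N)^{-1}=I-(H_{k+1}^{-1})_\circ N$, the matrices $(I+G_\circ N)^{\pm1}$ are bounded. We may therefore discard the off-diagonal part of $G_\circ$ at the cost of $O(|G_{ij}|)$. After this is done,
\[
 G_\circ^{-1}+N=\begin{pmatrix}1/g_i&-\zeta\\\bar\zeta&1/g_j\end{pmatrix}.
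\]
The inverse of this matrix has diagonal entries $1/(g_i^{-1}+r^2g_j)$ and $1/(g_j^{-1}+r^2g_i)$. Consequently, up to $O(|G_{ij}|)$, the entries $T_{ii}$ and $T_{jj}$ are the coefficients in the rank-one formulas for the replacements $x_i\to r^2g_j$ and $y_j\to r^2g_i$. Moreover,
\begin{equation}\label{eq:increment}
 \log\frac{\det H_{k+1}}{\det H_k}=\log\frac{1+r^2g_ig_j}{(1+x_ig_i)(1+y_jg_j)}+O(|G_{ij}|),
\end{equation}
and the left side is bounded.

\emph{Stationarity of the cavity values.} Let $\pi_k^\sR$ and $\pi_k^\sC$ be the empirical laws of $r^2g_e$ over the unused rows and columns. Let $\Delta_k$ be the sum of their expected $1$-Wasserstein distances to the laws of $y$ and $x$, respectively. We claim that $\max_{k\le(1-\delta)n}\Delta_k\to0$ for each $\delta>0$.

Changing one field, or transposing two rows or two columns in the ordering, changes $G$ by $O(1)$ in trace norm. It thus moves these empirical laws by $O(1/m)$. By bounded differences, they are uniformly within $o(1)$ of their means, in expectation. For $k=0$ the means are the laws of $y$ and $x$.

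Let $\varphi$ be $C^2$ and $1$-Lipschitz, and consider the sum $\sum_e\varphi(r^2g_e)$ over the unused rows $e\ne i$. Denote by $\Psi_i(s)$ its value when the field at $i$ alone is set to $s$, and define $\Psi_j(s)$ likewise. By \eqref{eq:ward} these functions are $O(1)$-Lipschitz. The step changes the sum by
\begin{equation}\label{eq:split}
 \Psi_i(r^2g_j)-\Psi_i(x_i)+\Psi_j(r^2g_i)-\Psi_j(y_j),
\end{equation}
up to an error of mean $O(\|\varphi\|_{C^2}m^{-1/2})$. To see this, write $\varphi(r^2g_e)=\Phi_e(G_{ee})$, with $\|\Phi_e\|_{C^2}=O(\|\varphi\|_{C^2})$. The increment of $G_{ee}$ is the sum of the two single-site increments, the cross term $-T_{ij}G_{ei}G_{je}-T_{ji}G_{ej}G_{ie}$, and an error $O(|G_{ij}|(|G_{ei}|^2+|G_{ej}|^2))$. To first order, the cross terms add up to bounded multiples of the $(j,i)$ and $(i,j)$ entries of $G\diag(\Phi_e')G$, with an error $O(|G_{ij}|)$. The other Taylor terms involving both sites are $O(|G_{ei}||G_{ej}|(|G_{ei}|^2+|G_{ej}|^2))$. After summation over $e$, all these terms have the stated order.

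The function $\Psi_i$ does not depend on $x_i$. Averaging over $j$ and over $x_i$ therefore shows that the first difference in \eqref{eq:split} has mean $O(\Delta_k)$, and the same holds for the second. Removing the uniform index $i$ does not change the mean of the empirical law. Thus
\[
 |\E\pi^\sR_{k+1}(\varphi)-\E\pi^\sR_k(\varphi)|\le\frac Cm\big(\Delta_k+\|\varphi\|_{C^2}m^{-1/2}\big),
\]
and similarly for columns. Smoothing the Lipschitz test functions gives $\Delta_k\le o(1)+\frac C{\delta n}\sum_{l<k}\Delta_l$, and Gronwall's lemma proves the claim.

\emph{Conclusion.} For $k\le(1-\delta)n$, each of the three factors in \eqref{eq:increment} is asymptotically distributed as $1+xy/r^2$. The increment thus has mean $-\E\log(1+xy/r^2)+o(1)$. The last $\delta n$ steps contribute $O(\delta n)$. This identifies the mean of $\frac1n\log\det H_n$. A transposition changes $\log\det H_n$ by $O(1)$, so its variance is $O(n)$.
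\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}(i)]
Average Proposition~\ref{prop:bethe} over $\arg z$ and use Jensen's formula. Together with $s_k(A-z)\le s_k(B)+r$ and (A1), this gives
\begin{equation}\label{eq:bounds}
 \tau-o(1)\le\phi_{n,t}(r)\le\int\log\big(t^2+(s+r)^2\big)\,d\nu+o(1).
\end{equation}
The derivatives $F_{n,t}$ and $\gamma_{n,t}$ are bounded, and are locally Lipschitz in $(r,t)$ uniformly in $n$. Along a subsequence, $\phi_{n,t}(r)$ therefore converges to some $\phi_t(r)$ in $C^1_{\rm loc}((0,\infty)^2)$.

The function $\phi_0:=\lim_{t\downarrow0}\phi_t$ is convex and nondecreasing in $\tau$, and $\phi_0-\tau\to0$ as $r\to\infty$ by \eqref{eq:bounds}. Its right derivative $F(r)$ with respect to $\tau$ thus defines a rotationally invariant probability measure through $\mu\{|z|\le r\}=F(r)$. The function
\[
 \int\log|z-w|^2\,\mu(dw)=\int\log\max\{|z|,|w|\}^2\,\mu(dw)
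\]
has the same derivative and the same behavior at infinity as $\phi_0(|z|)$. The two coincide, which proves \eqref{eq:brown}.
\end{proof}

By Proposition~\ref{prop:bethe}, $\phi_t$ is convex in $\log t$, so $t\partial_t\phi_t\le(\phi_1-\phi_0)/\log(1/t)$ for $t<1$. Hence, whenever $t_n\to0$ sufficiently slowly,
\begin{equation}\label{eq:slow}
 \gamma_{n,t_n}\to0\ \text{ locally uniformly in }r,\qquad
 F_{n,t_n}(r)\to F(r)\ \text{ at continuity points of }F.
\end{equation}
The second assertion follows from the convergence of the convex functions $\phi_{n,t_n}$ to $\phi_0$.

\subsection{Removing the regularization}\label{sec:eigen}

Let the phases be as in Theorem~\ref{thm:limit}(ii), fix $z\ne0$, and put $M=\Pi B-z\bar D$. This matrix has the singular values of $A-z$. For $h\in\mathbb R^n$ and $0<t\le1$, let $M_h=e^{-\diag(h)/2}Me^{\diag(h)/2}$ and
\[
 \cL_t(h):=\log\det(t^2+M_hM_h^*)=\log p_0(te^h,te^{-h}),
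\]
where
\[
 p_0(x,y):=\det\begin{pmatrix}\diag(x)&M\\-M^*&\diag(y)\end{pmatrix}
 =\sum_{|S|=|T|}x^Sy^T|\det M_{S^c,T^c}|^2 .
\]

\begin{lemma}[A capacity bound]\label{lem:capacity}
With probability tending to one,
\[
 \inf_h\cL_t(h)\le\log|\det M|^2+Ct^{1/4}n,
\]
where $C$ depends only on $z$ and the law of the phases.
\end{lemma}

\begin{proof}
A real polynomial is \emph{stable} if it is zero or does not vanish when all variables have positive imaginary part. We use three standard facts \cite{BB,Wag}. The determinant of a Hermitian matrix plus a diagonal matrix of variables is stable. Stability is preserved by real specialization and by $1-t\partial_x\partial_y$. If $c_{00}+c_{10}x+c_{01}y+c_{11}xy$ is stable, then $c_{00}c_{11}\le c_{10}c_{01}$.

Define $p_k=(1+t\partial_{x_k}\partial_{y_k})p_{k-1}|_{x_k=y_k=0}$. By the first two facts, every $p_k(x,-y)$ is stable. Fix positive values of the other variables and write $p_{k-1}=b_0+a_1x_k+a_2y_k+b_1x_ky_k$. The third fact gives $a_1a_2\le b_0b_1$, so
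\[
 \inf_{x_ky_k=t^2}p_{k-1}\le(\sqrt{b_0}+t\sqrt{b_1})^2\le(1+t)(b_0+tb_1)=(1+t)p_k,
\]
the infimum being over positive values. Iterating,
\[
 \inf_he^{\cL_t(h)}\le(1+t)^np_n,\qquad p_n=\sum_St^{|S|}|\det M_{S^c,S^c}|^2 .
\]

Now delete the indices of $S$ one at a time. When $i$ is deleted, the principal minor is divided by a factor $v-z\bar d_i$, where $v$ depends only on $\Pi$ and the phases that remain. We have $\sup_v\E|v-z\bar d_i|^{-1/2}\le C$. Integrating the phases in the order of deletion gives $\E|\det M_{S^c,S^c}/\det M|^{1/2}\le C^{|S|}$. By subadditivity of the fourth root,
\[
 \E\big(p_n/|\det M|^2\big)^{1/4}\le(1+Ct^{1/4})^n .
\]
Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:limit}]
Fix $t\le1$ and $\eps>0$. Choose $h$ with median zero and $\cL_t(h)\le\min\{\cL_t(0),\inf\cL_t+1\}$; this is possible because $\cL_t$ is invariant under adding constants. We claim that, for some $L=L(t,\eps,z)$ and with probability tending to one,
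\begin{equation}\label{eq:htight}
 \#\{i:h_i>L\}\le\eps n,\qquad \#\{i:h_i<-L\}\le\eps n .
\end{equation}
Suppose that the first bound fails; the second is treated in the same way. Let $c$ be as in Lemma~\ref{lem:expansion} and split $(0,L]$ into $k=\lceil4/c\rceil$ equal intervals. One of them contains at most $cn/4$ of the $h_i$. Let $J$ and $J'$ be the sets of indices above and below it. The block $M_{J^c,J}$ has at least $cn/2$ singular values of size at least $c/2$, so $M_{J',J}$ has at least $cn/4$ of them. In $M_h$ these are multiplied by at least $e^{L/(2k)}$. Hence
\[
 \cL_t(h)\ge\frac{cn}4\Big(\frac Lk+2\log\frac c2\Big)+n\log t^2,
\]
which exceeds $\cL_t(0)=O(n)$ for large $L$. This proves \eqref{eq:htight}.

The second identity in \eqref{eq:ward} holds for any positive diagonal, and shows that $\partial_{h_i}\partial_{h_k}\cL_t\le0$ for $i\ne k$. So $\cL_t$ is submodular. Let $h^0$ be the truncation of $h$ to $[-L,L]$. Two applications of submodularity give
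\[
 \cL_t(h)\ge\cL_t(h^0)+[\cL_t(h\vee L)-\cL_t(0)]+[\cL_t(h\wedge(-L))-\cL_t(0)].
\]
The vectors $h\vee L$ and $h\wedge(-L)$ are constant outside $\eps n$ indices, so they change $M$ by matrices of rank at most $2\eps n$. By interlacing, each bracket is at least $-\sum_{k\le2\eps n}\log(1+s_k(M)^2/t^2)$. By (A1), this is at least $-tn$ if $\eps$ is small enough. Since $p_0$ has nonnegative coefficients, Proposition~\ref{prop:bethe} gives
\[
 \cL_t(h^0)\ge\cL_{te^{-L}}(0)\ge n\phi_0(|z|)-o(n).
\]
With Lemma~\ref{lem:capacity}, we obtain $\frac1n\log|\det M|^2\ge\phi_0(|z|)-Ct^{1/4}-o(1)$. Also $\frac1n\log|\det M|^2\le\phi_t(|z|)+o(1)$. Letting $t\downarrow0$ yields
\[
 \frac1n\log|\det(A-z)|\longrightarrow\int\log|z-w|\,\mu(dw)\qquad\text{in probability}.
\]

By Fubini's theorem, every subsequence has a further one along which this holds almost surely for almost every $z$. The functions on the left are subharmonic and locally uniformly bounded above. They therefore converge in $L^1_{\rm loc}$ \cite[Theorem~4.1.9]{Hor}. Taking Laplacians gives $\mu_{A_n}\Rightarrow\mu$.
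\end{proof}

\section{Proof of the geometric properties}

{\it In this section we prove Theorem~\ref{thm:ring}. A \emph{regime} is a subsequence of dimensions, together with parameters $t=t_n\to0$ and $r=r_n$ converging in $(0,\infty)$, such that $\gamma_{n,t_n}(r_n)\to0$. We pass to further subsequences without comment.}

\subsection{Symmetries of the cavity equations}

Put $\xi=t+x$, $u=1/(t+y)$ and $\rho^2=r^2+t^2$. Define $\xi_i$ and $u_j$ in the same way, and let $\Xi$ and $U$ be the corresponding diagonal matrices. With
\[
 \widetilde B:=\Xi^{-1/2}BU^{1/2},\qquad \cG:=\cG(\widetilde B),
\]
we have $\cG=\diag(t+w)^{1/2}G\diag(t+w)^{1/2}$. Set
\[
 c_i(B;\Xi,U):=\min\Big\{\sum_{k\ne i}\xi_k|v_k|^2+\sum_ju_j|(B^*v)_j|^2:v_i=1\Big\}.
\]
This quantity is increasing and homogeneous of degree one in $(\Xi,U)$. Write $c_i=c_i(B;\Xi,U)$ and $c_j'=c_j(B^{-1};U,\Xi)$. Since
\[
 \cG_{\sR\sR}=\Xi^{1/2}(\Xi+BUB^*)^{-1}\Xi^{1/2},\qquad
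 I-\cG_{\sC\sC}=U^{1/2}\big(U+B^{-1}\Xi(B^{-1})^*\big)^{-1}U^{1/2},
\]
the Schur complement formula gives
\[
 \cG_{ii}=\frac{\xi_i}{\xi_i+c_i},\qquad 1-\cG_{jj}=\frac{u_j}{u_j+c_j'},
\]
that is, $1/g_i=t+c_i$ and $1/g_j=t+1/c'_j$. With $t'=t/\rho^2$, the cavity equations become
\begin{equation}\label{eq:sym}
 u\eqd\frac{t+c_\bi}{\rho^2+tc_\bi},\qquad \xi\eqd\frac{t'+c'_\bj}{\rho^{-2}+t'c'_\bj}.
\end{equation}
They have two symmetries.
\begin{itemize}[leftmargin=*,itemsep=0pt]
\item \emph{Transposition} exchanges $x$ and $y$, and replaces $(B,\xi,u)$ by $(B^*,1/u,1/\xi)$.
\item \emph{Inversion} replaces $(B,\xi,u,\rho,t)$ by $(B^{-1},u,\xi,1/\rho,t')$.
\end{itemize}
In a regime, $t(x+y)/(r^2+xy)\to0$ in probability. It follows that
\begin{equation}\label{eq:regime}
 \frac{\max\{\xi,u\}}t\to\infty,\qquad t\min\{\xi,u\}\to0,\qquad
 F_{n,t}=\E\frac{\xi}{\xi+r^2u}+o(1),
\end{equation}
the first two limits being in probability.

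\subsection{Each family of fields has one scale}

\begin{proposition}[Tightness]\label{prop:scale}
In every regime, $\log\xi$ and $\log u$ are tight after centering at their medians.
\end{proposition}

\begin{proof}
Otherwise one of the two laws has mass bounded below on both sides of an interval whose length diverges. Divide this interval into a diverging number of parts of diverging length, and choose the part of least total mass for the two laws. We obtain $\theta=\theta_n$ and $L=L_n\to\infty$ such that $\xi$ and $u$ avoid $[\theta/L,\theta L]$ with probability tending to one. Moreover, the limits
\[
 p=\lim\Pp(\xi>\theta),\qquad q=\lim\Pp(u>\theta)
\]
exist and at least one of them lies in $(0,1)$. The sets $I=\{i:\xi_i>\theta\}$ and $J=\{j:u_j>\theta\}$ are independent random sets with these asymptotic densities.

\emph{Case 1: $p,q\in(0,1)$.} Let $S=\Xi+BUB^*$ and $S_1=\Xi P_I+BUP_JB^*$. As $\cG_{ee}=\beta_e+tG_{ee}$, the cavity equations give
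\begin{equation}\label{eq:count}
\begin{split}
 \frac1n\E\Tr S_1S^{-1}&=\E[\cG_{\bi\bi};\bi\in I]+\E[1-\cG_{\bj\bj};\bj\in J]\\
 &\le\E[\beta;\xi>\theta]+\E[1-\beta;u>\theta]+\gamma_{n,t}\le1-(1-p)(1-q)+o(1).
\end{split}
\end{equation}

We now bound the trace from below. Only $o(n)$ fields lie in $[\theta/L,\theta L]$. Only $o(n)$ singular values of $B$ exceed $L^{1/4}$ and, by interlacing, only $o(n)$ nonzero singular values of $BP_J$ are below $L^{-1/4}$. Hence, as quadratic forms on a subspace of codimension $o(n)$,
\[
 S-S_1\le2\theta L^{-1/2},\qquad S_1\ge\theta L^{1/2}(P_I+Q_J).
\]
By the min-max principle, $\Tr S_1S^{-1}\ge n-k_\delta-o(n)$ for each fixed $\delta\in(0,1/9)$, where $k_\delta$ is the number of eigenvalues of $P_I+Q_J$ in $[0,\delta]$.

Put $T=P_{I^c}Q_J^\perp P_{I^c}$, where $Q_J^\perp$ is the projection complementary to $Q_J$. A unit vector $v$ in the spectral subspace just mentioned satisfies $\|Tv-v\|\le3\sqrt\delta$. Thus $k_\delta(1-3\sqrt\delta)^2\le\|T\|_F^2$. Averaging first over $I$, and using $\sum_{k\ne i}|(Q_J)_{ik}|^2=\ell_i(1-\ell_i)$, we find
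\[
 \frac1n\E\|T\|_F^2=(1-p)(1-q)-p(1-p)\E\Upsilon(J)+o(1).
\]
By Lemma~\ref{lem:span}, this contradicts \eqref{eq:count} for small $\delta$.

\emph{Case 2: one of $p,q$ belongs to $\{0,1\}$.} Inversion maps $(p,q)$ to $(q,p)$, and transposition maps it to $(1-q,1-p)$. The argument below uses only \eqref{eq:sym} and nondegeneracy, so we may assume $p=0$ and $0<q<1$.

We have $u\ge t/\rho^2$, while $u<\theta/L$ with positive probability. Hence $t=o(\theta)$. By \eqref{eq:sym}, the set $I_1=\{i:c_i\ge\theta\sqrt L\}$ has expected size at least $qn-o(n)$. Replace each $\xi_i$ by $\max\{\xi_i,\theta\}$, which increases the $c_i$. For the new fields, $\cG_{ii}\le L^{-1/2}$ on $I_1\setminus I$, and
\[
 \widetilde B\approx N:=\theta^{-1/2}BU^{1/2}P_J .
\]
So $\cG_{\sR\sR}\approx(I+NN^*)^{-1}\ge Q_J^\perp$, and therefore $\E\sum_{i\in I_1}(1-\ell_i(J))=o(n)$. As $\E\sum_i\ell_i(J)=qn+o(n)$, we also get $\E\sum_{i\notin I_1}\ell_i(J)=o(n)$. Thus $\E\Upsilon(J)\to0$, contradicting Lemma~\ref{lem:span}.
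\end{proof}

\subsection{Absence of gaps}

\begin{proposition}[Positivity of the radial density]\label{prop:gap}
In a regime in which $F_{n,t}$ stays away from $0$ and $1$, we have $\liminf\chi_{n,t}>0$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:scale} and \eqref{eq:regime}, there is $\theta=\theta_n$ such that $\log(\xi/\theta)$ and $\log(u/\theta)$ are both tight, with $t/\theta\to0$ and $t\theta\to0$. Consequently $\log(\theta y)$ is tight, $Z\approx\cG$, and $\widetilde B$ and $\widetilde B^{-1}$ are tight. In particular, the limiting singular value laws of $Z_{\sR\sC}$ have no atom at zero. Suppose that $\chi_{n,t}\to0$.

\emph{Step 1: the derivatives of the fields are spread out.} Put $\Theta_e=\eta_e+\bar\eta_e$. Since
\[
 \Theta_i-\Theta_j=(\eta_i-\bar\eta_j)-(\eta_j-\bar\eta_i),
\]
\eqref{eq:dirichlet} gives $\E\sum_{i,j}|Z_{ij}|^2(\Theta_i-\Theta_j)^2=o(n)$. For each real $s$, it follows that
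\[
 \diag(e^{\mathrm is\Theta_i})Z_{\sR\sC}\approx Z_{\sR\sC}\diag(e^{\mathrm is\Theta_j}).
\]
Multiply by $Y=Z_{\sR\sC}^*(\delta+Z_{\sR\sC}Z_{\sR\sC}^*)^{-1}$ and take normalized traces. As $n\to\infty$ and then $\delta\downarrow0$, both $Z_{\sR\sC}Y$ and $YZ_{\sR\sC}$ approach the identity in normalized trace norm. Thus $\E e^{\mathrm is\Theta_\bi}-\E e^{\mathrm is\Theta_\bj}\to0$.

By \eqref{eq:laws}, $\Theta_\bi\eqd a+b+1$ and $\Theta_\bj\eqd a+b-1$. Therefore $\sin(s)\,\E e^{\mathrm is(a+b)}\to0$ for every $s$. By Esseen's inequality, $\sup_v\Pp(|a+b-v|\le2)\to0$. The variables $a$ and $b$ are independent, so along a subsequence one of them has vanishing concentration function. By transposition we may assume that
\begin{equation}\label{eq:spread}
 \omega_n:=\sup_v\Pp(|b-v|\le1)\longrightarrow0 .
\end{equation}

\emph{Step 2: rows cannot branch.} We show that
\begin{equation}\label{eq:branch}
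 \frac1n\E\sum_{i\in\sR}\sum_{j\in\sC}\sum_{f\ne j}\kappa_{ij}\kappa_{if}\longrightarrow0,
\end{equation}
where $f$ runs over $\sR\sqcup\sC$. Recall that the rows of $\kappa$ have sums at most one. If $|\eta_j-\eta_f|>1$, then $1\le2(\eta_j-\bar\eta_i)^2+2(\eta_f-\bar\eta_i)^2$. By \eqref{eq:dirichlet}, such terms contribute at most $8\chi_{n,t}$. The terms with $\theta y_j\notin[1/K,K]$ contribute at most $\Pp(\theta y\notin[1/K,K])$, which is small for large $K$.

For the remaining terms, let $Z^{(j)}$ and $\kappa^{(j)}$ be computed with $y_j$ replaced by $1/\theta$. The denominator in the rank-one formula is $(1+y_jg_j)/(1+g_j/\theta)\in[1/K,K]$. Hence
\[
 |Z_{ij}|\le K^{3/2}|Z^{(j)}_{ij}|,\qquad |Z_{if}|\le|Z^{(j)}_{if}|+K^2|Z^{(j)}_{ij}||Z^{(j)}_{jf}|,
\]
and so $\kappa_{ij}\kappa_{if}\le C_K\kappa^{(j)}_{ij}(\kappa^{(j)}_{if}+\kappa^{(j)}_{jf})$. The right side sums over $i$ and $f$ to at most $2C_K$. Together with $\eta_f$, it is independent of $\eta_j\eqd b$. By \eqref{eq:spread}, the terms with $|\eta_j-\eta_f|\le1$ therefore contribute at most $2C_K\omega_n\to0$. This proves \eqref{eq:branch}.

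\emph{Step 3: conclusion.} Let $j(i)\in\sC$ maximize $\kappa_{ij}$. The contribution of row $i$ to the sum in \eqref{eq:branch} is at least
\[
 \Big(\sum_{j\in\sC}\kappa_{ij}\Big)\Big(\sum_{f\ne j(i)}\kappa_{if}\Big).
\]
For $i=\bi$, the first factor is bounded away from zero in probability, because $Z_{\sR\sC}$ has few small singular values. So the second factor tends to zero. Up to $\approx$, the block $\cG_{\sR\sR}$ is thus diagonal and $\cG_{\sR\sC}$ has one entry per row. By Lemma~\ref{lem:mono}, $\widetilde B$ is asymptotically monomial. So is $B=(\Xi/\theta)^{1/2}\widetilde B(U/\theta)^{-1/2}$, contrary to (A2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ring}(i)]
Let $r_-$ and $r_+$ be the infimum and supremum of $|z|$ on $\supp\mu$, so that $0<F<1$ on $(r_-,r_+)$. If $r_-=r_+$ there is nothing to prove. Otherwise let $[r_1,r_2]\subset(r_-,r_+)$ and take $t_n$ as in \eqref{eq:slow}. By monotonicity, $F_{n,t_n}$ stays uniformly away from $0$ and $1$ on $[r_1,r_2]$. Proposition~\ref{prop:gap}, applied at the minimizers of $\chi_{n,t_n}$, gives $c>0$ with $\chi_{n,t_n}\ge c$ on $[r_1,r_2]$ for large $n$. Integrating and passing to the limit,
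\[
 F(r')-F(r)\ge c\log(r'^2/r^2),\qquad r_1<r<r'<r_2 .
\]
Rotational invariance now gives both assertions.
\end{proof}

\subsection{The two radii}

\begin{lemma}[Lower semicontinuity of row norms]\label{lem:rows}
Let $M\approx N$. Suppose that for each $\eps>0$ there is a sequence $N'$ with bounded operator norms such that $\limsup_n\Pp(\|N_\bi-N'_\bi\|>\eps)\le\eps$. Then $\|M_\bi\|\ge\|N_\bi\|-o(1)$.
\end{lemma}

\begin{proof}
Take a projection $Q$ of corank $o(n)$ with $\|(M-N)Q\|=o(1)$. Then $\|M_\bi\|\ge\|N_\bi Q\|-o(1)$. Moreover $\|N_\bi(I-Q)\|\le\|N_\bi-N'_\bi\|+\|N'_\bi(I-Q)\|$, and the last term has mean square $o(1)$.
\end{proof}

\begin{proposition}[Fractional moment criterion]\label{prop:radii}
Let $r>0$ be a continuity point of $F$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If $\cN_q(B)<r$ for some $q\in(0,2]$, then $F(r)=1$.
\item If $F(r)=1$, then $\cN_q(B)\le r$ for some $q\in(0,2]$.
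\end{enumerate}
Both statements also hold with $(B,r,F(r))$ replaced by $(B^{-1},1/r,1-F(r))$.
\end{proposition}

\begin{proof}
Besides \eqref{eq:slow}, we use only \eqref{eq:sym}, \eqref{eq:regime}, Proposition~\ref{prop:scale} and nondegeneracy. The last assertion therefore follows by inversion.

(a) Put $p=q/2$. Choose $B'\approx B$ and a subsequence along which $\frac1n\sum_{i,j}|B'_{ij}|^{2p}\to m<r^{2p}$. Keep $t$ fixed. The variables $\xi_i$ and $u_j$ are then bounded above and below, so replacing $B$ by $B'$ changes $\cG$ by a matrix $\approx0$. Also, $(t+c_i)/(\rho^2+tc_i)$ is a Lipschitz function of $\cG_{ii}$. The choice of the $i$th basis vector for $v$ gives $c_i(B';\Xi,U)\le\sum_j|B'_{ij}|^2u_j$. Hence \eqref{eq:sym} and subadditivity imply
\[
 \rho^{2p}\,\E u^p\le t^p+m\,\E u^p+o(1).
\]
So $\limsup_n\E(u/t)^p$ is bounded uniformly for small $t$. If $t_n\to0$ slowly enough, then $u/t$ is tight and \eqref{eq:slow} holds. By \eqref{eq:regime}, $\xi/t\to\infty$ and $F(r)=1$.

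(b) Take $t_n$ as in \eqref{eq:slow}. By \eqref{eq:regime}, $\xi/u\to\infty$ and $tu\to0$ in probability. Divide all $\xi_i$, $u_j$ and $c_i$ by the median of $u$. By Proposition~\ref{prop:scale} we may assume that, after this normalization, $u$ converges in law to some $u_\infty\in(0,\infty)$ and $\xi\to\infty$ in probability. By \eqref{eq:sym}, $c_\bi$ is asymptotically stochastically dominated by $r^2u_\infty$.

\emph{Step 1: linearization.} Let $V$ be the matrix whose $i$th column is the minimizer defining $c_i$. Choose $L\to\infty$ with $\Pp(\xi\le L)\to0$. Erase from $V-I$ the $o(n)$ rows with $\xi_k\le L$ and the $o(n)$ columns with $c_i>\sqrt L$. What remains has squared Frobenius norm at most $n/\sqrt L$. Hence $V\approx I$, and $B^\sharp:=V^*B$ satisfies
\begin{equation}\label{eq:sharp}
 B^\sharp\approx B,\qquad \sum_j|B^\sharp_{ij}|^2u_j\le c_i .
\end{equation}

\emph{Step 2: a representative with controlled rows.} Couple two copies of the fields antithetically, so that for each $j$ at least one copy of $u_j$ is at least its median $1$. Take the $j$th column of $B^\sharp$ from that copy. This produces $B^\flat\approx B$ with $\|B^\flat_\bi\|$ tight.

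Let $E_K$ be the spectral projection of $B^*B$ on $[0,K^2]$, and put $B^{(K)}=BE_K$. Lemma~\ref{lem:rows}, applied to $B^\flat E_K\approx B^{(K)}$, gives $\|B^{(K)}_\bi\|\le\|B^\flat_\bi\|+o(1)$ for each $K$. For $K<K'$,
\[
 \|B^{(K')}_i-B^{(K)}_i\|^2=\|B^{(K')}_i\|^2-\|B^{(K)}_i\|^2 .
\]
We may assume that $\E\arctan\|B^{(K)}_\bi\|^2$ converges for each integer $K$; the limits increase with $K$. Choose $K_n\to\infty$ so slowly that, for $N:=B^{(K_n)}$, the norm $\|N_\bi\|$ is tight and $\E\arctan\|N_\bi\|^2$ tends to the supremum of these limits. Then $N\approx B$, and $\|N_\bi-B_\bi^{(K)}\|\to0$ in probability as $n\to\infty$ and then $K\to\infty$.

Put $w_{ij}=|N_{ij}|^2$ and $W_i=\sum_jw_{ij}$. Apply Lemma~\ref{lem:rows} to $B^\sharp$ and $N$, both multiplied on the right by $\diag(u_j\wedge L)^{1/2}$. By \eqref{eq:sharp},
\begin{equation}\label{eq:linear}
 \sum_jw_{\bi j}(u_j\wedge L)\le c_\bi+o(1)
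\end{equation}
for each fixed $L$, and hence for some sequence $L=L_n\to\infty$.

\emph{Step 3: the smoothing inequality.} The functions $\psi_n(s)=-\log\E e^{-s(u\wedge L_n)}$ are concave and increasing. They converge locally uniformly to $\psi(s)=-\log\E e^{-su_\infty}$, which is positive for $s>0$ and vanishes at $0$. The weights $w_{ij}$ are deterministic, so \eqref{eq:linear} gives
\begin{equation}\label{eq:smoothing}
 \limsup_{n\to\infty}\frac1n\sum_i\Big(1-e^{-\sum_j\psi_n(sw_{ij})}\Big)\le\psi(r^2s).
\end{equation}
For each integer $R\ge1$, let $\Lambda^R$ be a weak limit of the measures
\[
 \frac1n\sum_{i:W_i\le R}\sum_j\min\{1,Rw_{ij}\}\,\delta_{w_{ij}\vee R^{-1}}
\]
on $[1/R,R]$, taken along a common subsequence. By concavity,
\[
 \psi_n(sw)\ge\min\{1,Rw\}\,\psi_n\big(s(w\vee R^{-1})\big).
\]
For a row with $W_i\le R$, the sum of the right sides is at most $R^2\psi_n(Rs)$. Using $1-e^{-v}\ge v(1-v)$ in \eqref{eq:smoothing}, we get
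\[
 \psi(r^2s)\ge\big(1-R^2\psi(Rs)\big)\int\psi(sw)\,\Lambda^R(dw).
\]

The function $l(v)=\log\psi(e^v)$ is nondecreasing and $1$-Lipschitz. Choose $Y\to\infty$ along which $-l(-Y)/Y$ converges to some $p\in[0,1]$. Divide the last inequality by $\psi(r^2s)$ and average over $v=\log(r^2s)\in[-Y,-\sqrt Y]$. The average of $l(v+v')-l(v)$ tends to $pv'$, locally uniformly in $v'$. Jensen's inequality therefore gives $\int(w/r^2)^p\,\Lambda^R(dw)\le1$. In other words,
\begin{equation}\label{eq:key}
 \lim_{n\to\infty}\frac1n\sum_{i:W_i\le R}\sum_j\min\{w_{ij}^p,R^{1-p}w_{ij}\}\le r^{2p}\qquad\text{for all }R .
\end{equation}

Erase from $N$ the rows with $W_i>R$ and, if $p<1$, also the entries with $w_{ij}<1/R$. For large $R$ the erased rows are a small fraction of all rows. By \eqref{eq:key}, the erased entries in the other rows have squared sum at most $(R^{p-1}r^{2p}+o(1))n$. Letting $R\to\infty$ slowly, we obtain $B'\approx B$ with
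\[
 \frac1n\sum_{i,j:B'_{ij}\ne0}|B'_{ij}|^{2p}\le r^{2p}+o(1).
\]
If $p=0$, then $B'$ has at most $n+o(n)$ nonzero entries and rank $n-o(n)$. It is then monomial up to $o(n)$ entries, contrary to (A2). So $p>0$ and $\cN_{2p}(B)\le r$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:ring}]
Part (ii) follows from Proposition~\ref{prop:radii}, since the continuity points of $F$ are dense.

Under the hypotheses of (iii), $\|B-N\|_F^2=o(n)$ in the preceding proof. Also, the rows with $W_i>R$ carry a part of $\frac1n\|N\|_F^2$ that vanishes as $R\to\infty$, uniformly in $n$. For $r>r_+$, \eqref{eq:key} thus gives $\int\min\{w^{p-1},R^{1-p}\}\,d\Lambda\le r^{2p}$ for every $R$. Hence $\int w^{p-1}d\Lambda\le r^{2p}$ for some $p\in(0,1]$. Conversely, erasing the small entries of $B$ as above shows that $\cN_{2p}(B)^{2p}\le\int w^{p-1}d\Lambda$ for all $p\in(0,1]$. This proves \eqref{eq:explicit}, and the argument for $B^{-1}$ is the same.
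\end{proof}

\section{Proofs for the heavy-tailed models}

\begin{proof}[Proof of Corollary~\ref{cor:heavy}]
Let $M_n$ be either of the two random matrices. For the self-normalized model we take real symmetric $X_{ij}$, which is allowed by the universality in \cite[Theorem~2.1]{HL}. We use the following inputs from that theorem and from \cite[Theorems~1.1 and~1.2]{BCCP}. For each $z$, the measures $\nu_{M_n-z}$ converge in probability to a deterministic $\nu_z$. The limiting eigenvalue law is obtained by Hermitization, so its potential is $\int\log s\,d\nu_z$ almost everywhere.

\emph{The hypotheses.} For the self-normalized model, $\nu_0(\{0\})=0$ because $\int\log s\,d\nu_0$ is finite \cite[Theorem~2.1]{HL}. The Markov matrix is obtained from the self-normalized matrix with the same $X_{ij}$ by multiplying row $i$ by a factor at least $\max_j(M_n)_{ij}$. This maximum converges in law to a positive variable, so again $\nu_0(\{0\})=0$.

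The rows of $M_n$ are i.i.d., have norm at most one and have exchangeable coordinates. By symmetry in the first model and by the row sum in the second, a row $m$ satisfies
\[
 \E[m^*m]\le\frac1nI+\frac1{n(n-1)}\mathbf 1\mathbf 1^* .
\]
In particular $\E\int s^4\,d\nu_{M_n}\le3$. Let $M'$ be $M_n$ without its $i$th row $m$. The Schur complement formula gives
\[
 1\big/\big[(t^2+M_nM_n^*)^{-1}\big]_{ii}=t^2+m\,t^2(t^2+M'^*M')^{-1}m^*.
\]
The mean of the right side is at most $t^2+\int t^2/(t^2+s^2)\,d\nu_0+o(1)$, which tends to zero as $n\to\infty$ and then $t\downarrow0$.

Since $\Pi_nM_n\eqd M_n$, Proposition~\ref{prop:bethe} shows that $\phi_{n,t}(r)$, computed for $B=M_n$, converges in probability to $\int\log(t^2+s^2)\,d\nu_r$. By the law of large numbers for the rows, the measures in Theorem~\ref{thm:ring}(iii) converge in probability, along a subsequence if necessary, to a deterministic $\Lambda$.

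By Markov's inequality and a diagonal argument, we can choose deterministic realizations $B_n$ of $M_n$ with the following properties. The fourth moments of $\nu_{B_n}$ are bounded, all the above convergences hold for rational $r$ and $t$, and
\begin{equation}\label{eq:infinite}
 \lim_{t\downarrow0}\limsup_{n\to\infty}\E\Big[1\big/\big[(t^2+BB^*)^{-1}\big]_{\bi\bi}\Big]=0 .
\end{equation}
Then (A1) holds, and the measure $\mu$ in \eqref{eq:brown} is the limiting eigenvalue law of $M_n$. As before, we may take $B$ invertible.

\emph{The inner radius.} The matrix $T=(B^*B)^{1/2}(t^2+B^*B)^{-1/2}$ is a contraction, and $(TB^{-1})^*(TB^{-1})=(t^2+BB^*)^{-1}$. Let $N\approx B^{-1}$. Apply Lemma~\ref{lem:rows} to the adjoints of $TN\approx TB^{-1}$. By \eqref{eq:infinite}, the norm of a uniform column of $N$ tends to infinity in probability. Hence $\cN_q(B^{-1})=\infty$ for all $q\le2$.

The same fact gives (A2). Otherwise, along a subsequence, $B^{-1}\approx N$ for a tight monomial $N$, whose column norms are its singular values. Theorem~\ref{thm:ring} thus applies, and $r_-=0$.

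\emph{The outer radius.} For the self-normalized model, $\Lambda$ is a probability measure on $[0,1]$, so \eqref{eq:explicit} gives $r_+=1$, in agreement with \cite{HL}. For the Markov model, the ranked entries of a row converge to a Poisson--Dirichlet sequence $(\zeta_k)$ of index $\alpha$ \cite[Lemma~2.1]{BCCP}. The entries beyond the $K$th have squared sum at most $1/K$. Thus $\Lambda=\E\sum_k\zeta_k^2\delta_{\zeta_k^2}$. By \cite[equation~(6)]{PY},
\[
 \int w^{q/2-1}\,d\Lambda=\E\sum_k\zeta_k^q=\frac{\Gamma(q-\alpha)}{\Gamma(q)\Gamma(1-\alpha)}\qquad\text{for }q>\alpha,
\]
and the expectation is infinite for $q\le\alpha$. Formula \eqref{eq:explicit} gives $r_+=r_\alpha$, and the choice $q=2$ gives $r_\alpha\le\sqrt{1-\alpha}$.
\end{proof}

\end{document}
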